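\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\newtheorem{pr}[te]{Proposition}
\newtheorem{de}[te]{Definition}
\newtheorem{con}[te]{Conjecture}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\Gc{{\mathcal G}}\def\Ic{{\mathcal I}}\def\Lc{{\mathcal L}}
\def\Nc{{\mathcal N}}\def\Pc{{\mathcal P}}
\def\les{\lessapprox}\def\ges{\gtrapprox}

\begin{document}
\title{Small cap decoupling without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demeter, Guth and Wang proved sharp decoupling for the parabola into $R^\alpha$ evenly spaced small caps. We prove the same inequality, in the same optimal range of exponents, for every family of caps that satisfies an $\alpha$-dimensional non-concentration condition. The result holds for all $0<\alpha\le1$, in the range $2\le p\le\min(6,2+\frac2\alpha)$.

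As a consequence we obtain the sharp $L^p$ Fourier decay, for all $p\ge2$, of arbitrary Frostman measures on the parabola. The case $p=6$ is the conjectured bound $R^{2-\min(3\alpha,1+\alpha)+\epsilon}$. The proof combines the two-ends Furstenberg inequality of Wang and Wu with a multiscale $TT^*$ argument.
\end{abstract}
\maketitle

\section{A brief overview of small caps for the parabola}

For an interval $\gamma\subset\R$ let
$$\Nc_\gamma(\delta)=\{(\xi,\eta):\;\xi\in\gamma,\;|\eta-\xi^2|\le\delta\},$$
and let $\Pc_\gamma F$ be the Fourier projection of $F:\R^2\to\mathbb C$ to $\gamma\times\R$. We write $e(z)=e^{2\pi iz}$. Our starting point is the following theorem.

\begin{te}[{\cite[Theorem 3.1]{DGW}}]\label{old}
Let $\frac12\le\alpha\le1$, and let $\Gc$ be a partition of $[-1,1]$ into intervals of length $\sim R^{-\alpha}$. If $\widehat F$ is supported in $\Nc_{[-1,1]}(R^{-1})$ and $2\le p\le2+\frac2\alpha$, then
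$$\|F\|_{L^p(\R^2)}\lesssim_\epsilon R^{\alpha(\frac12-\frac1p)+\epsilon}\Big(\sum_{\gamma\in\Gc}\|\Pc_\gamma F\|_{L^p(\R^2)}^p\Big)^{\frac1p}.$$
\end{te}

The case $\alpha=\frac12$ follows from \cite{BD}. The theorem has since been refined in several ways. Fu, Guth and Maldague \cite{FGM} found the sharp superlevel set estimates, and Guth and Maldague \cite{GM1} gave a proof by wave envelopes. Johnsrude \cite{J} obtained a logarithmic constant. Caps of other sizes and shapes are treated in \cite{MO} and \cite{KWY}. The companion conjecture of \cite{DGW} for the moment curve was settled in $\R^3$ by Guth and Maldague \cite{GM2}, and in higher dimensions by Jeong and Oh \cite{JO}.

In all these results the caps form a partition into pieces of equal size. Accordingly, the exponential sum estimate \cite[Corollary 3.2]{DGW} asks for $R^\alpha$ frequencies that are $R^{-\alpha}$-separated. We show that this spacing is not needed. It is enough that no interval contains more frequencies than an $\alpha$-dimensional set would.

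\section{A conjecture}

\begin{de}
Let $0<\alpha\le1$ and $D\ge1$. An $(R,\alpha,D)$-family is a collection $\Gc$ of pairwise disjoint intervals $\gamma\subset[-2,2]$ with $R^{-1}\le|\gamma|\le R^{-1/2}$, such that each interval $I$ with $|I|\ge R^{-1}$ meets at most $D(R|I|)^\alpha$ of them.
\end{de}

The partition in Theorem \ref{old} is such a family, with $D=O(1)$. So is any $\alpha$-dimensional Katz--Tao set of intervals of length $R^{-1}$. We put
$$p_\alpha=\min\Big(6,\,2+\frac2\alpha\Big).$$
Square root cancellation cannot hold beyond this exponent. Indeed, the sum
\begin{equation}\label{example}
\sum_{\xi\in R^{-\alpha}\Z\cap[0,1]}e(x\xi+t\xi^2)
\end{equation}
has size $\sim R^\alpha$ on a proportion $\gtrsim R^{-\min(3\alpha,1+\alpha)}$ of $[0,R]^2$.

Whether \eqref{example} is the worst case has been studied in the language of Frostman measures.

\begin{con}\label{conj}
Let $\mu$ be a measure on the arc $\{(\xi,\xi^2):|\xi|\le1\}$ with $\mu(B(z,r))\le r^\alpha$ for all $z$ and $r$. Then
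$$\int_{B(0,R)}|\widehat\mu|^6\lesssim_\epsilon R^{2-\min(3\alpha,1+\alpha)+\epsilon}.$$
\end{con}

This problem originates with Orponen \cite{O}, who improved the elementary exponent $2-2\alpha$ by a small amount. Orponen, Puliatti and Py\"or\"al\"a \cite{OPP} proved the conjecture for $\alpha\ge\frac23$. They also proved it for all $\alpha$, with $6$ replaced by a large exponent depending on $\alpha$ and $\epsilon$. Demeter and Wang \cite{DW} proved it for Ahlfors--David regular measures with $\alpha\le\frac12$. Further estimates for general measures, short of the conjectured one, are in \cite{DD} and \cite{DO}. To our knowledge, the remaining cases were open, as was the sharp estimate at the exponent $2+\frac2\alpha$ for general measures with $\frac12<\alpha<1$.

Theorem \ref{old} does not give these bounds. An $\alpha$-dimensional set may have $R^{\alpha(1-\alpha)}$ points in an interval of length $R^{-\alpha}$, so splitting it into separated sets costs a power of $R$. The main difficulty is that the set may be sparse at some scales and dense at others. The frequencies responsible for a large value may also change from point to point.

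\section{The new results and the method of proof}

\begin{te}\label{main}
Let $0<\alpha\le1$ and let $\Gc$ be an $(R,\alpha,D)$-family. Let $F$ be a Schwartz function with $\widehat F$ supported in $\bigcup_{\gamma\in\Gc}\Nc_\gamma(R^{-1})$. Then for $2\le p\le p_\alpha$
$$\|F\|_{L^p(\R^2)}\lesssim_\epsilon R^\epsilon(D^2R^{\alpha})^{\frac12-\frac1p}\Big(\sum_{\gamma\in\Gc}\|\Pc_\gamma F\|_{L^p(\R^2)}^p\Big)^{\frac1p}.$$
\end{te}

This contains Theorem \ref{old}. By \eqref{example}, the range of $p$ and the exponent of $R$ are sharp for each $\alpha$. We do not address the factor $R^\epsilon$.

\begin{co}\label{decay}
Let $\mu$ be a complex measure on $[-1,1]$ with $|\mu|(I)\le|I|^\alpha$ for each interval $I$ of length at least $R^{-1}$. Then for each $p\ge2$ and each square $Q_R$ of side $R$
$$\int_{Q_R}\Big|\int e(x\xi+t\xi^2)\,d\mu(\xi)\Big|^pdx\,dt\lesssim_\epsilon R^{2-\frac\alpha2\min(p,p_\alpha)+\epsilon}.$$
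In particular, Conjecture \ref{conj} is true for all $0<\alpha\le1$.
\end{co}

\begin{proof}
The integrand is $O(1)$, so we may assume $p\le p_\alpha$. After modulating $\mu$, we may center $Q_R$ at the origin. Partition $[-1,1]$ into intervals of length $R^{-1}$. For dyadic $\theta\le1$, let $\mu_\theta$ be the restriction of $\mu$ to those intervals of mass $\sim\theta R^{-\alpha}$. There are $\lesssim R^\alpha/\theta$ of them. Their triples split into $O(1)$ many $(R,\alpha,O(1/\theta))$-families.

Multiply the transform of $\mu_\theta$ by a Schwartz function that is at least $1$ on $Q_R$ and has spectrum in a small multiple of $B(0,R^{-1})$. Theorem \ref{main} bounds the $L^p$ norm by
$$R^\epsilon(\theta^{-2}R^\alpha)^{\frac12-\frac1p}\cdot\theta R^{-\alpha}R^{\frac2p}(R^\alpha/\theta)^{\frac1p}=\theta^{\frac1p}R^{\frac2p-\frac\alpha2+\epsilon}.$$
Now sum over $\theta$.
\end{proof}

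For atomic $\mu$, this removes the separation hypothesis from \cite[Corollary 3.2]{DGW}.

\begin{co}
Assume that $\Xi\subset[-1,1]$ has $\lesssim(R|I|)^\alpha$ points in each interval $I$ with $|I|\ge R^{-1}$. If $|a_\xi|\le1$ and $2\le p\le p_\alpha$, then
$$\Big(\frac1{R^2}\int_{Q_R}\Big|\sum_{\xi\in\Xi}a_\xi e(x\xi+t\xi^2)\Big|^pdx\,dt\Big)^{\frac1p}\lesssim_\epsilon R^{\frac\alpha2+\epsilon}.$$
\end{co}

Let us describe the method. Theorem \ref{main} is deduced from a large value estimate for arbitrary data, Theorem \ref{large}, in which $\alpha$ does not appear. To prove that estimate we dualize. We place unit masses on the set of large values, and expand them in longer and longer wave packets. At each length $r$ we record their total energy $M$ and their largest density $H$ in a box. We then study the quantity $rH^2/M^5$.

If $M$ grows steadily over a range of scales, the packets receive energy from both of their ends. The two-ends Furstenberg inequality then shows that $rH^2/M^5$ does not decrease. Suppose instead that $M$ stops growing at a scale after which this quantity only decreases. Then a dispersive estimate shows that $M$ never grows again.

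Several ingredients come from earlier work. Bounding oscillatory sums by tube incidences is the strategy of \cite{DGW} and \cite{DW}. Two-ends Furstenberg inequalities were brought to restriction theory by Wang and Wu \cite{WW1}, building on Ren and Wang \cite{RW}. Our boxes are the wave envelopes of \cite{GWZ}. The dispersive estimate is a multiscale form of the Tomas--Stein argument. Uniform sets and almost linear ranges of scales are used as in \cite{KS}. We do not use decoupling.

\section{A large value estimate}

Let $R$ be a power of $4$. For $g\in L^2(\R)$ write $Eg(x,t)=\int g(\xi)e(x\xi+t\xi^2)\,d\xi$.

\subsection{Wave packets and boxes}
Fix a real $\chi\in C_c^\infty((-1,1))$ with $\sum_{a\in\Z}\chi(\cdot-a)^2=1$. Let $r\in[1,R]$ be a power of $4$. A \emph{packet of length $r$} is a triple $T=(J_T,\xi_T,y_T)$. Here $J_T\subset[0,R)$ is a dyadic interval of length $r$ with left endpoint $t_T$, while $\xi_T\in r^{-1/2}\Z$ and $y_T\in\frac12r^{1/2}\Z$. We associate with $T$ the function and the line
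$$\phi_T(\xi)=\tfrac1{\sqrt2}\,r^{\frac14}\chi\big(r^{\frac12}(\xi-\xi_T)\big)e(-y_T\xi-t_T\xi^2),\qquad \ell_T(t)=y_T-2\xi_T(t-t_T).$$
For each fixed $J$, the functions $\phi_T$ with $J_T=J$ form a Parseval frame of $L^2(\R)$. We write $g_T=\langle g,\phi_T\rangle$.

Let $\rho\in[r^{-1/2},1]$ be dyadic. A \emph{box of length $r$ and shape $\rho$} is a set of packets of length $r$ of the form
$$B=\{T:\;J_T=J,\;\xi_T\in\tau,\;y_T\in I\},$$
where $\tau$ and $I$ are dyadic intervals of lengths $\rho$ and $\rho r$. Such a box has $2\rho^2r$ elements, and we call $\rho r$ its width. Boxes of a given length are nested. Define
$$K_r(g)=\sup_B\frac1{\rho r}\sum_{T\in B}|g_T|^2,$$
where the supremum is over the boxes of length $r$ and of all shapes $\rho$.

\begin{te}\label{large}
Let $g\in L^2(\R)$ and $\lambda>0$. The number $N$ of packets of length $1$ with $|g_T|\ge\lambda$ satisfies
$$\lambda^2N\lesssim_\epsilon R^\epsilon\|g\|_2^2\,\max_{1\le r\le R}\;r\min\Big(1,\frac{K_r(g)}{\lambda^2}\Big)^2.$$
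\end{te}

\subsection{Theorem \ref{large} implies Theorem \ref{main}}
Changing $R$ by a bounded factor affects only the constants below, so we take $R$ to be a power of $4$. At the cost of a factor $O(\log R)$, we may assume that the intervals in $\Gc$ have comparable lengths. Let $\chi_\gamma$ be a bump function adapted to $3\gamma$ and equal to $1$ on $\gamma$. For functions $h=(h_\gamma)_{\gamma\in\Gc}$ on $\R$, put $g=\sum_\gamma\chi_\gamma\widehat{h_\gamma}$. Since $|\gamma|\le R^{-1/2}$,
\begin{equation}\label{kernel}
\|E(\chi_\gamma\widehat{h_\gamma})(\cdot,t)\|_p\lesssim\|h_\gamma\|_p\qquad(|t|\le R,\;1\le p\le\infty).
\end{equation}

Assume first that $|h_\gamma|\le1_{X_\gamma}$. We claim that
\begin{equation}\label{carleson}
K_r(g)\lesssim D^2R^{2\alpha}r^{-\alpha}.
\end{equation}
Fix a box $B=(J,\tau,I)$ of shape $\rho$ and width $w=\rho r$, and let $t_J$ be the left endpoint of $J$. Only $O(D(R\rho)^\alpha)$ intervals $\gamma$ contribute to the coefficients $g_T$, $T\in B$. For these, put $u_\gamma=E(\chi_\gamma\widehat{h_\gamma})(\cdot,t_J)$. Since $w\ge r^{1/2}$, Bessel's inequality and the decay of the packets give
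$$\sum_{T\in B}|g_T|^2\lesssim\int\Big|\sum_\gamma u_\gamma\Big|^2\omega .$$
Here $\omega\ge0$ is a weight adapted to $I$, with $\int\omega\lesssim w$ and with spectrum in $[-\frac1w,\frac1w]$. Each $3\gamma$ lies within $\frac1w$ of $O(D(R/w)^\alpha)$ others, and $|u_\gamma|\lesssim1$ by \eqref{kernel}. So the integral is
$$\lesssim w\,D^2(R\rho)^\alpha(R/w)^\alpha=wD^2R^{2\alpha}r^{-\alpha},$$
which is \eqref{carleson}.

If $\alpha\ge\frac12$, we use $\min(1,z)^2\le z^{1/\alpha}$ in Theorem \ref{large}. If $\alpha\le\frac12$, we use $\min(1,z)^2\le z^2$ and $r^{1-2\alpha}\le R^{1-2\alpha}$. In both cases we find
$$\lambda^{p_\alpha}N\lesssim_\epsilon R^{1+\epsilon}(D^2R^\alpha)^{\frac{p_\alpha}2-1}\sum_\gamma|X_\gamma|.$$
This is a restricted weak type estimate for the linear map that sends $h$ to the coefficients $g_T$ of length $1$. The same map has norm $O(R^{1/2})$ on $L^2$, and norm $O(R)$ on $L^\infty$.

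Marcinkiewicz interpolation gives the strong type bound for $2\le p<p_\alpha$. Interpolating an exponent close to $p_\alpha$ with $\infty$ gives it at $p_\alpha$, with a further loss of $R^\epsilon$. For $|\xi_T|\lesssim1$ and $t\in J_T$, a packet of length $1$ satisfies $|E\phi_T(x,t)|\lesssim(1+|x-y_T|)^{-2}$. Hence, for $2\le p\le p_\alpha$,
\begin{equation}\label{free}
\|Eg\|_{L^p(\R\times[0,R])}\lesssim_\epsilon R^{\frac1p+\epsilon}(D^2R^\alpha)^{\frac12-\frac1p}\Big(\sum_\gamma\|h_\gamma\|_p^p\Big)^{\frac1p}.
\end{equation}

Now let $F$ be as in Theorem \ref{main}, and put $g_s(\xi)=\widehat{F(\cdot,s)}(\xi)e(-s\xi^2)$. Then $F(x,t)=Eg_t(x,t)$. So for $0\le t\le R$
$$|F(x,t)|\le\frac1R\int_0^R\big(|Eg_s(x,t)|+|E(R\partial_sg_s)(x,t)|\big)\,ds.$$
At time $s$, the two free solutions under the integral equal $F(\cdot,s)$ and $G(\cdot,s)$, where $\widehat G=2\pi iR(\eta-\xi^2)\widehat F$. On $\Nc_\gamma(R^{-1})$ this multiplier agrees with a bump function adapted to an $R^{-1/2}\times R^{-1}$ rectangle. Thus $\|\Pc_\gamma G\|_p\lesssim\|\Pc_\gamma F\|_p$.

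By \eqref{kernel}, \eqref{free} and H\"older's inequality in $s$, the norm of $F$ on the strip $\R\times[0,R]$ is bounded as in Theorem \ref{main}, in terms of the norms of $\Pc_\gamma F$ and $\Pc_\gamma G$ on that strip. Summing $p$th powers over translates of the strip finishes the proof. \qed

\section{A Kakeya-type decomposition}

In this section, lines $x=a+bt$ have $|a|,|b|\lesssim1$ and are identified with the points $(a,b)$. The numbers $0<\kappa_2<\kappa_1<1$ are fixed, and the constants may depend on them. The following theorem is our only deep input. It is \cite[Theorem 2.1]{WW1}, in a slightly weakened form. It is also the case of Katz--Tao $(\delta,1)$-sets of lines in \cite{WW2}.

\begin{te}[Two-ends Furstenberg inequality]\label{WW}
Let $\Lc$ be a $\delta$-separated set of lines, with $O(\varrho/\delta)$ of them in each square of side $\varrho\ge\delta$ in the parameter plane. For each $\ell\in\Lc$, let $Y(\ell)$ be a set of $\sim n$ squares of the $\delta$-grid that meet $\ell\cap\{0\le t\le1\}$. Assume that $O(\delta^{\kappa_2}n)$ of these squares lie over any time interval of length $\delta^{\kappa_1}$. Then
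$$\#\bigcup_{\ell\in\Lc}Y(\ell)\gtrsim\delta^{\kappa_1}(\delta n)^{1/2}\sum_{\ell\in\Lc}\#Y(\ell).$$
\end{te}

Suppose instead that $\Lc$ is a multiset, and that for some $A\ge1$
\begin{equation}\label{KT}
\text{each square of side $\varrho\in[\delta,1]$ contains at most $A\varrho/\delta$ lines.}
\end{equation}
Then the conclusion holds with an extra factor $A^{-1}$. Indeed, take a maximal subset with at most $\varrho/\delta$ lines in each dyadic square of side $\varrho\in[\delta,1]$. The maximal squares in which equality holds cover $\Lc$. So this subset has $\gtrsim\#\Lc/A$ elements, and we apply the theorem to it.

Let $\delta$ and $\delta^{\kappa_1}$ be dyadic. For $t\in\delta\Z\cap[0,1)$, let $q(\ell,t)$ be the grid square containing the point of $\ell$ at time $t$.

\begin{lem}\label{decomp}
Assume \eqref{KT} and let $n>0$. The pairs $(\ell,t)$ can be partitioned into sets $\Ic_1,\Ic_2,\Ic_3$ with the following properties.
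\begin{enumerate}
\item Each square equals $q(\ell,t)$ for at most $\mu$ pairs in $\Ic_1$, where
$$\mu=C\log(1/\delta)\,A\,\delta^{-\kappa_1}(\delta n)^{-1/2}.$$
\item Each line occurs in at most $n$ pairs of $\Ic_2$.
\item For each $\ell$, the set of $t$ with $(\ell,t)\in\Ic_3$ consists of all the times in $O(\delta^{-\kappa_2}\log\frac1\delta)$ dyadic intervals of length $\delta^{\kappa_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with all pairs, and perform the following operations for as long as one of them removes something.
\begin{itemize}
\item If a square has at most $\mu$ remaining pairs, move them to $\Ic_1$.
\item If a line has at most $n$ remaining pairs, move them to $\Ic_2$.
\item If a dyadic interval of length $\delta^{\kappa_1}$ contains more than a fraction $\delta^{\kappa_2}$ of the remaining pairs of a line, move those pairs to $\Ic_3$.
\end{itemize}
The first two operations are applied at most once to each square and to each line. The third is applied $O(\delta^{-\kappa_2}\log\frac1\delta)$ times to each line.

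Suppose that $P>0$ pairs remain at the end. They occupy fewer than $P/\mu$ squares. On the other hand, for some $n'\ge n$, the lines with $\sim n'$ remaining pairs account for $\gtrsim P/\log\frac1\delta$ of them. These lines satisfy the two-ends hypothesis. So the number of squares is
$$\gtrsim A^{-1}\delta^{\kappa_1}(\delta n)^{1/2}P/\log\tfrac1\delta.$$
This is a contradiction if $C$ is large, so no pairs remain.

Finally, whenever an interval was used for a line $\ell$ in the third operation, reassign to $\Ic_3$ all pairs $(\ell,t)$ with $t$ in that interval. This preserves (1) and (2).
\end{proof}

\section{The dual wave packet decomposition}

We begin the proof of Theorem \ref{large}. Fix a small $\epsilon$ with $1/\epsilon\in\Z$. A large integer $m=m(\epsilon)\ge1/\epsilon$ will be chosen in Section \ref{end}. After cutting $[0,R)$ into $O_m(1)$ intervals, we may assume that $R=\sigma^m$, where $\sigma$ is a large power of $4$. Put
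$$r_j=\sigma^j\quad(0\le j\le m),\qquad L=\sigma^{1/m}.$$
Packets and boxes of length $r_j$ are said to be of \emph{level} $j$. At level $j$ we use only the shapes $\rho=\sigma^{-k/2}$, $0\le k\le j$.

From now on, the constants in $\lesssim$ and $\sim$ may depend on $m$. We write $X\les Y$ if $X\le\sigma^CY$ for large $R$, with $C$ \emph{independent} of $\epsilon$ and $m$. Norms of sequences are $l^2$ norms.

Let $\T_0$ be the set of $N\ge1$ packets of length $1$ with $|g_T|\ge\lambda$. Since $K_1(g)\ge\lambda^2$, there is nothing to prove unless
\begin{equation}\label{nontrivial}
\|g\|_2^2\le\lambda^2N.
\end{equation}

\subsection{Passing to the next level}
Let $T'$ and $T$ have levels $j-1$ and $j$, with $J_{T'}\subset J_T$. Then $\langle\phi_{T'},\phi_T\rangle=0$ unless $|\xi_T-\xi_{T'}|\le2r_{j-1}^{-1/2}$. Integration by parts gives, for each $k$,
$$|\langle\phi_{T'},\phi_T\rangle|\lesssim_k\sigma^{-\frac14}\big(1+r_j^{-\frac12}|\ell_T(t_{T'})-y_{T'}|\big)^{-k}.$$
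Define the matrix $U_j$ by $U_j(T,T')=\langle\phi_{T'},\phi_T\rangle$ if $J_{T'}\subset J_T$ and $|\ell_T(t_{T'})-y_{T'}|\le Lr_j^{1/2}$, and by $U_j(T,T')=0$ otherwise.

By Schur's test, the second condition changes the operator by $O(R^{-100})$ in norm. Thus the frame property has two consequences. First, $\|U_jc\|\le2\|c\|$ if $c$ is supported on a single time interval of level $j-1$. Second, for every $c$,
\begin{equation}\label{pairing}
\sum_Tg_T\overline{U_jc(T)}=\sum_{T'}g_{T'}\overline{c(T')}+O(R^{-99}\|g\|_2\|c\|).
\end{equation}

Put $c_0(T)=g_T/|g_T|$ on $\T_0$, and $c_0=0$ elsewhere. We construct $c_j=1_{\T_j}U_jc_{j-1}$, for suitable sets $\T_j$ of packets of level $j$.

Given $c_{j-1}$, the sequence $U_jc_{j-1}$ has at most $R^{O(1)}N$ nonzero entries, each of size at most $R^{O(1)}$. Discard the entries smaller than a large negative power of $R$, and sort the others by dyadic size. Next, go through the shapes from the smallest to the largest. At each shape, subdivide every class according to the dyadic number of its elements in a box of that shape. Boxes are nested, so each step keeps or removes whole boxes of the earlier shapes.

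This produces $O(\log R)^{m+2}$ classes. We let $\T_j$ be one that maximizes $|\sum_{T\in\T_j}g_T\overline{U_jc_{j-1}(T)}|$. By \eqref{nontrivial}, the discarded entries and the error in \eqref{pairing} are negligible. Only logarithms are lost at each step, so
\begin{equation}\label{big}
\Big|\sum_Tg_T\overline{c_j(T)}\Big|\ge\sigma^{-1}\lambda N\qquad(0\le j\le m).
\end{equation}

On $\T_j$ we have $|c_j(T)|\sim b_j$ for some number $b_j$. Let $N_j(\rho)$ be the number of boxes of level $j$ and shape $\rho$ that meet $\T_j$, and define
$$M_j=\|c_j\|^2,\qquad H_j=\max_\rho\frac{M_j}{N_j(\rho)\rho r_j},\qquad A_j=H_jr_j^{1/2}.$$
A shape attaining the maximum will be called \emph{densest}. By construction, each box $B$ of shape $\rho$ that meets $\T_j$ satisfies
\begin{equation}\label{uniform}
\|1_Bc_j\|^2\sim\frac{M_j}{N_j(\rho)}\le H_j\rho r_j.
\end{equation}

\subsection{The propagator}
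For $i<j$ let $V=1_{\T_j}U_j\cdots1_{\T_{i+1}}U_{i+1}$, so that $c_j=Vc_i$. The two levels will be clear from the context. We say that $T$ and $T'$ are \emph{linked} if $V(T,T')\ne0$. Each $T\in\T_j$ is linked to some $T'\in\T_i$. We need three properties of $V$.
\begin{itemize}
\item[(V1)] If $T$ and $T'$ are linked, then $J_{T'}\subset J_T$, $|\xi_T-\xi_{T'}|\lesssim r_i^{-1/2}$, and $|\ell_T-\ell_{T'}|\lesssim Lr_j^{1/2}$ on $J_{T'}$.
\item[(V2)] If $c$ is supported on a single time interval of level $i$, then $\|Vc\|\lesssim\|c\|$.
\item[(V3)] $|V(T,T')|\les(r_i/r_j)^{1/4}$.
\end{itemize}
The first two follow by composing the single steps. For the third, note that (V1) leaves $O(L)$ choices for the packet at each intermediate level, and that $L^m=\sigma$. We also have $M_{j+1}\le4\sigma M_j$.

The quantity we study is
$$\Psi_j=A_j^2\Big(\frac N{M_j}\Big)^5.$$
It satisfies
\begin{equation}\label{lip}
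\Psi_0\ge1,\qquad\Psi_{j+1}\ges\Psi_j.
\end{equation}
The first inequality is clear. For the second, (V1) gives $N_{j+1}(\rho)\lesssim N_j(\rho)$ for each shape $\rho$ of level $j$. Hence $A_{j+1}/A_j\ges M_{j+1}/M_j$, and $\Psi_{j+1}/\Psi_j\ges(M_j/M_{j+1})^3\ges1$.

\begin{pr}\label{key}
There is a level $i$ with $\Psi_i\ge R^{-2\epsilon}$ and $M_m\le R^\epsilon M_i$.
\end{pr}

\begin{proof}[Proof that Proposition \ref{key} implies Theorem \ref{large}]
Apply the Cauchy--Schwarz inequality to \eqref{big} at level $i$, covering $\T_i$ by boxes of a densest shape. This gives
$$\lambda N\les\big(K_{r_i}(g)/H_i\big)^{1/2}M_i.$$
Therefore
$$\frac{M_i}N=\frac{r_i}{\Psi_i}\Big(\frac{H_iN^2}{M_i^2}\Big)^2\les R^{2\epsilon}r_i\Big(\frac{K_{r_i}(g)}{\lambda^2}\Big)^2.$$
We also have $M_i/N\lesssim r_i$. At level $m$ there is only one time interval, so \eqref{big} gives
\begin{equation}\label{top}
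\lambda^2N\le\sigma^2\|g\|_2^2\,M_m/N.
\end{equation}
It remains to use $M_m\le R^\epsilon M_i$ and $\sigma\le R^\epsilon$.
\end{proof}

\section{Two estimates for the growth of the energy}

\subsection{The two-ends estimate}
Let $i<j$. For $T\in\T_j$ and a time interval $J\subset J_T$ of level $i$, put
$$c(T,J)=V(1_Jc_i)(T).$$
Here $1_J$ restricts to the packets whose time interval lies in $J$. Thus $c_j(T)=\sum_Jc(T,J)$. We write $t_J$ for the left endpoint of $J$.

\begin{lem}\label{twoends}
Let $i<h<j$ and assume $M_j\ge\sigma M_h$. Let $\rho$ be a shape of level $i$ whose width $W=\rho r_i$ is at least $\sigma r_j^{1/2}$. Put
$$\mu=\frac{r_j}{r_h}\cdot\frac{H_jW}{b_j^2}\Big(\frac{r_j}{r_i}\Big)^{\frac12}\Big(\frac{M_i}{M_j}\Big)^{\frac12}.$$
Then there is a set $\Ic$ of pairs $(T,J)$ such that
\begin{equation}\label{carried}
M_j\lesssim b_j\sum_{(T,J)\in\Ic}|c(T,J)|,
\end{equation}
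and such that for all $J$, $\xi_0$ and $x_0$
\begin{equation}\label{mult}
\#\{T:\;(T,J)\in\Ic,\;|\xi_T-\xi_0|\lesssim\rho,\;|\ell_T(t_J)-x_0|\lesssim W\}\les\mu.
\end{equation}
\end{lem}

\begin{proof}
Fix a box $B$ of level $j$ and shape $\rho$. Apply a shear and a dilation that send its time interval and its width to $1$. The lines of the packets in $\T_j\cap B$ become lines with bounded parameters. With $\delta=r_i/r_j$, a square of the $\delta$-grid corresponds to a time interval of level $i$ and a spatial interval of length $W$.

A square of side $\varrho\ge\delta$ in the parameter plane is covered by $O(1)$ boxes of level $j$ and of a shape between $\varrho\rho$ and $\sigma^{1/2}\varrho\rho$. By \eqref{uniform}, condition \eqref{KT} holds with $A\les H_jW/b_j^2$.

Apply Lemma \ref{decomp} in each $B$, with
$$\delta^{\kappa_1}=\frac{r_h}{r_j},\qquad\kappa_2=\frac1{2m},\qquad n=\frac{M_j}{\sigma M_i}.$$
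Let $\Ic$ be the union of the sets $\Ic_1$. The pairs counted in \eqref{mult} belong to $O(1)$ boxes $B$, and to $O(1)$ squares in each of them. So \eqref{mult} holds.

Write $c_j=c^{(1)}+c^{(2)}+c^{(3)}$, where $c^{(k)}(T)$ is the sum of $c(T,J)$ over the pairs in $\Ic_k$. By the Cauchy--Schwarz inequality and (V2),
$$\|c^{(2)}\|^2\le n\sum_J\|V(1_Jc_i)\|^2\lesssim M_j/\sigma.$$
Next, $c^{(3)}(T)$ is a sum of $O(\sigma^{1/2}\log R)$ terms $V(1_{J'}c_h)(T)$, where the $J'$ are time intervals of level $h$. In the same way,
$$\|c^{(3)}\|^2\lesssim\sigma^{1/2}(\log R)M_h\le\sigma^{-1/2}(\log R)M_j.$$
Thus $M_j\lesssim|\langle c_j,c^{(1)}\rangle|$ for large $R$, and \eqref{carried} follows.
\end{proof}

We use this lemma in two ways. The first applies when the densest boxes are much wider than the packets.

\begin{co}\label{wide}
Let $i<h<j$ and $M_j\ge\sigma M_h$. If a densest shape $\rho$ of level $i$ satisfies $\rho r_i\ge\sigma r_j^{1/2}$, then
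$$\Psi_i\les(r_j/r_h)^2\,\Psi_j.$$
\end{co}

\begin{proof}
Split $c_i$ among the boxes $Q$ of level $i$ and shape $\rho$. Let $J$ be the time interval of $Q$. By (V1) and \eqref{mult}, there are $\les\mu$ pairs $(T,J)\in\Ic$ with $V(1_Qc_i)(T)\ne0$. So \eqref{carried}, (V2) and the Cauchy--Schwarz inequality give
$$M_j\les b_j\mu^{\frac12}\sum_Q\|1_Qc_i\|\le b_j\mu^{\frac12}\big(N_i(\rho)M_i\big)^{\frac12}.$$
Square this and insert $N_i(\rho)=M_i/(H_iW)$. The result is
$$\Big(\frac{M_j}{M_i}\Big)^{\frac52}\les\frac{r_j}{r_h}\cdot\frac{A_j}{A_i}.\qedhere$$
\end{proof}

The second use is designed for the case when single packets are essentially densest, that is, when $b_j^2$ is close to $A_j$.

\begin{co}\label{thin}
Let $a<i<h<j$, where $i=\lceil\frac{a+j}2\rceil+1$. If $M_j\ge\sigma M_h$, then
$$\frac{M_j}{M_a}\Big(\frac{M_j}{M_i}\Big)^{\frac12}\les\frac{r_j}{r_h}\cdot\frac{A_j}{b_ab_j}.$$
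\end{co}

\begin{proof}
Apply Lemma \ref{twoends} with $\rho=r_a^{-1/2}$. Then $\sigma r_j^{1/2}\le W\le\sigma^2r_j^{1/2}$, so
$$\mu\les\frac{r_j}{r_h}\cdot\frac{A_j}{b_j^2}\Big(\frac{r_j}{r_a}\Big)^{\frac14}\Big(\frac{M_i}{M_j}\Big)^{\frac12}.$$
We have $c(T,J)=\sum V(T,T')c_a(T')$, where the sum is over $T'\in\T_a$ with $J_{T'}\subset J$. If $T$ is linked to such a $T'$, then (V1) gives $|\xi_T-\xi_{T'}|\lesssim\rho$ and
$$|\ell_T(t_J)-\ell_{T'}(t_J)|\lesssim Lr_j^{1/2}+\rho r_i\lesssim W.$$
Thus each $T'$ contributes to $\les\mu$ terms in \eqref{carried}. By (V3),
$$M_j\les b_j\,\mu\,(r_a/r_j)^{\frac14}\sum_{T'}|c_a(T')|\lesssim b_j\,\mu\,(r_a/r_j)^{\frac14}M_a/b_a.\qedhere$$
\end{proof}

\subsection{The dispersive estimate}

\begin{lem}\label{disp}
Let $i<j$. Then either $M_j\lesssim M_{j-1}$, or there is a level $l$ with $i\le l<j$ such that
$$\Big(\frac{M_j}{M_i}\Big)^2\les\frac{A_jA_l}{A_i^2}.$$
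\end{lem}

\begin{proof}
Let $\rho$ be a densest shape of level $i$, and put $W=\rho r_i$. Let $l$ be the largest index in $[i,j-1]$ with $r_l^{1/2}\le W$. We use three kinds of boxes:
\begin{itemize}
\item boxes $Q$ of level $i$ and shape $\rho$ that meet $\T_i$;
\item boxes $S$ of level $l$ and shape $W/r_l$ that meet $\T_l$;
\item boxes $B$ of level $j$ and shape $\rho$ that meet $\T_j$.
\end{itemize}
By \eqref{uniform}, $\|1_Sc_l\|^2\lesssim H_lW$. For each $Q$, fix a point $z_Q$ on one of its lines, at a time in its time interval. For each $S$, choose a box $Q(S)$ containing a packet linked to a packet of $S$. If $l=i$, take $Q(S)=S$.

By (V1), the lines of $S$ pass within $O(LW)$ of $z_{Q(S)}$. If $T$ has level $j$ and is linked to a packet of $S$, then
\begin{equation}\label{passes}
\ell_T\text{ passes within }O(LW+Lr_j^{1/2})\text{ of }z_{Q(S)},
\end{equation}
and $\xi_T$ is within $O(W/r_l)$ of the frequencies of $S$. In particular, $Q(S)$ together with the value of $\xi_T$ up to an error $\les W/r_l$ leaves $\les1$ choices for $S$.

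\smallskip
\emph{Step 1. Selecting the boxes $B$.}
Say that $Q$ is near $B$ if the time interval of $B$ contains that of $Q$, and if throughout the former the lines of $Q$ stay within $O(\rho r_j)$ of those of $B$. By \eqref{passes}, if $T\in B$ is linked to a packet of $S$, then $Q(S)$ is near $B$.

Each $Q$ is near $O(1)$ boxes $B$. So at least half of the boxes $B$ have $\lesssim N_i(\rho)/N_j(\rho)$ boxes $Q$ near them. Call these $B$ good. By \eqref{uniform}, the good boxes carry $\gtrsim M_j$ of the energy of $c_j$. The number of triples $(B,Q,Q')$, with $B$ good and with both $Q$ and $Q'$ near $B$, is
\begin{equation}\label{triples}
\lesssim N_i(\rho)^2/N_j(\rho).
\end{equation}

\smallskip
\emph{Step 2. Expanding the square.}
Write $c_j=\sum_JV(1_Jc_{j-1})$, where $J$ runs over the time intervals of level $j-1$. Expand $\sum|c_j(T)|^2$ over the packets $T$ in good boxes. By (V2), the pairs of equal or adjacent intervals contribute $O(M_{j-1})$. The other pairs contribute at most
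\begin{equation}\label{far}
\sum_{B\text{ good}}\;\sum_{S,S'}\;\sum_{T\in B}|V(1_Sc_l)(T)|\,|V(1_{S'}c_l)(T)|,
\end{equation}
where the time intervals of $S$ and $S'$ are separated by at least $r_{j-1}$.

\smallskip
\emph{Step 3. One triple.}
Fix $(B,Q,Q')$. We claim that the terms of \eqref{far} with $Q(S)=Q$ and $Q(S')=Q'$ add up to
\begin{equation}\label{one}
\les H_lW(r_l/r_j)^{1/2}.
\end{equation}
In each nonzero term, $\ell_T$ satisfies \eqref{passes} at both $z_Q$ and $z_{Q'}$. These two points are separated by $r_{j-1}$ in time.

If $l=j-1$, then $r_j^{1/2}\les W$, so $\xi_T$ is determined up to $\les W/r_l$. Hence there are $\les1$ pairs $(S,S')$. By (V2) and the Cauchy--Schwarz inequality, each contributes $\lesssim H_lW$. This gives \eqref{one}, since $r_j/r_l=\sigma$.

If $l<j-1$, then $W<r_{l+1}^{1/2}$. Now $\ell_T$ is determined up to $\les r_j^{1/2}$ at two distant times. So there are $\les1$ choices for $T$, and then $\les1$ pairs $(S,S')$. Each $S$ has $\les1$ packets, so (V3) gives
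$$|V(1_Sc_l)(T)|\les(r_l/r_j)^{1/4}(H_lW)^{1/2}.$$
Again \eqref{one} follows.

\smallskip
\emph{Step 4. Conclusion.}
If the first alternative of the lemma fails, then \eqref{far} is $\gtrsim M_j$. By \eqref{triples} and \eqref{one},
$$M_j\les\frac{N_i(\rho)^2}{N_j(\rho)}H_lW\Big(\frac{r_l}{r_j}\Big)^{\frac12}.$$
Insert $N_i(\rho)=M_i/(H_iW)$ and $1/N_j(\rho)\le H_j\rho r_j/M_j$. The right hand side is then at most $M_i^2A_jA_l/(M_jA_i^2)$, as required.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{end}

Put
$$f(j)=\log_\sigma(M_j/N),\qquad\psi(j)=\log_\sigma\Psi_j=2\log_\sigma A_j-5f(j).$$
Then $f(0)=0$ and $f(j+1)\le f(j)+2$. By \eqref{nontrivial} and \eqref{top}, $f(m)\ge-2$. In this section $C$, $c$ and the constants in $O(\cdot)$ are absolute.

\subsection{Choosing a range of scales}
We need a standard differentiation lemma.

\begin{lem}\label{linear}
Given $\eta>0$ and a positive integer $\Delta_0$, there is $m$ with the following property. For each $f$ as above there is a multiple $\Delta$ of $\Delta_0$, dividing $m$, such that on all but $\eta m/\Delta$ of the windows $[k\Delta,(k+1)\Delta]$ the function $f$ is within $\eta\Delta$ of an affine function.
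\end{lem}

\begin{proof}
Let $m=\Delta_0q^n$. The function $u(j)=3j-f(j)$ is increasing. So the polygon through the points $(j,u(j))$, $j\in\Delta\Z$, has length $O(m)$. This length does not decrease under refinement. Hence for some $\Delta=\Delta_0q^k$, $1\le k\le n$, passing from $\Delta$ to $\Delta/q$ adds only $O(m/n)$ to it.

On all but $\eta m/\Delta$ windows, the chord has length $O(\Delta/\eta)$ and the added length is $O(\Delta/(\eta n))$. If $n$ is large, the new vertices in such a window are within $\eta\Delta/2$ of the chord, measured vertically. By monotonicity, the remaining values of $u$ are within a further $O(\Delta/(\eta q))$ of it. Take $q$ large.
\end{proof}

Apply the lemma with $\eta=\epsilon^8$ and $\Delta_0=\epsilon^{-10}$. This fixes $m$.

If $\psi(m)\ge-2\epsilon m$, then Proposition \ref{key} holds with $i=m$. Assume the contrary. Call $j$ a \emph{record} if $\psi(j)\ge-2\epsilon m$ and
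\begin{equation}\label{record}
\psi(l)\le\psi(j)-\epsilon(l-j)\qquad\text{for all }l\ge j.
\end{equation}
Consider the nonincreasing function $j\mapsto\max_{l\ge j}(\psi(l)+\epsilon l)$. By \eqref{lip}, it starts at a nonnegative value and drops by at most $C$ at each step. It ends below $-\epsilon m$. Each index at which it drops from a value $\ge-\epsilon m$ is a record. So there are at least $c\epsilon m$ records.

Consequently there is a window of length $\Delta$ that contains at least $4\epsilon^2\Delta$ records, and on which $f$ is within $\epsilon^8\Delta$ of an affine function. Let $\vartheta$ be the slope of that function. Choose records $a<j$ in the window such that $j-a\ge\epsilon^2\Delta$, and such that $j+\epsilon^2\Delta$ is still in the window.

\subsection{The slope is small}
We claim that $\vartheta\le\epsilon/100$. Suppose not, and put
$$t=\epsilon^4\Delta,\qquad d=\epsilon^6\Delta.$$
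Whenever $l-d$ and $l$ lie in the window, we have $f(l)-f(l-d)\ge\vartheta d-2\epsilon^8\Delta\ge1$. That is,
\begin{equation}\label{grow}
M_l\ge\sigma M_{l-d}.
\end{equation}

Let $k\in\{a,j\}$, and let $\rho$ be a densest shape of level $k$. Suppose that $\rho r_k\ge\sigma r_{k+t}^{1/2}$. By \eqref{grow}, Corollary \ref{wide} applies to the levels $k<k+t-d<k+t$, and it gives
$$\psi(k)\le\psi(k+t)+2d+C.$$
This contradicts \eqref{record}, since $\epsilon t>2d+C$. Hence $\rho r_k^{1/2}<\sigma^{1+t/2}$.

A box of level $k$ and shape $\rho$ has $2\rho^2r_k$ packets. So $H_k\lesssim b_k^2\rho$, and therefore
$$A_k\les\sigma^{t/2}b_k^2\qquad(k=a,j).$$
Now apply Corollary \ref{thin} with $h=j-d$, using \eqref{grow} again. We obtain
$$\frac{M_j}{M_a}\Big(\frac{M_j}{M_i}\Big)^{\frac12}\les\sigma^{d+\frac t2}\Big(\frac{A_j}{A_a}\Big)^{\frac12},\qquad i=\Big\lceil\frac{a+j}2\Big\rceil+1.$$
Since $f$ is almost affine on the window and $\vartheta\le3$,
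$$2(f(j)-f(i))\ge f(j)-f(a)-O(\epsilon^8\Delta).$$
Raising the previous inequality to the fourth power, we find
$$5(f(j)-f(a))\le2\log_\sigma(A_j/A_a)+O(\epsilon^4\Delta).$$
This says that $\psi(a)\le\psi(j)+O(\epsilon^4\Delta)$. But \eqref{record} gives $\psi(j)\le\psi(a)-\epsilon^3\Delta$. For small $\epsilon$ this is a contradiction, and the claim is proved.

\subsection{The energy does not grow again}
Put $t_0=\epsilon^2\Delta$. We prove by induction on $k\ge a$ that
\begin{equation}\label{induct}
f(k)-f(a)\le\frac{\epsilon t_0}{50}+\frac{k-a}m.
\end{equation}
For $k\le a+t_0$, this follows from $\vartheta\le\epsilon/100$.

Let $k>a+t_0$, and apply Lemma \ref{disp} to the levels $a<k$. In the first alternative we have $f(k)\le f(k-1)+\frac1m$ for large $R$, and \eqref{induct} follows.

In the second alternative, for some $l$ with $a\le l<k$,
\begin{align*}
4(f(k)-f(a))\le{}&\psi(k)-\psi(a)+5(f(k)-f(a))\\
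&+\psi(l)-\psi(a)+5(f(l)-f(a))+C.
\end{align*}
By \eqref{record}, the induction hypothesis and $f(k)\le f(k-1)+2$, this yields
$$\epsilon t_0\le\epsilon(k-a)\le f(k)-f(a)+5(f(l)-f(a))+C\le\frac{6\epsilon t_0}{50}+O(1).$$
This is impossible, because $\epsilon t_0\ge\epsilon^{-7}$. So \eqref{induct} holds for all $k\ge a$.

In particular $f(m)\le f(a)+\epsilon m$. Since $a$ is a record, we also have $\psi(a)\ge-2\epsilon m$. Thus Proposition \ref{key} holds with $i=a$. This completes the proofs of Theorems \ref{large} and \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{DD} S. Dasu and C. Demeter, \emph{Fourier decay for curved Frostman measures}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{DGW} C. Demeter, L. Guth and H. Wang, \emph{Small cap decouplings}, with an appendix by D. R. Heath-Brown, Geom. Funct. Anal. 30 (2020), 989--1062.

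\bibitem{DO} C. Demeter and W. O'Regan, \emph{Incidence estimates for quasi-product sets and the sum-product problem}, preprint.

\bibitem{DW} C. Demeter and H. Wang, \emph{Szemer\'edi--Trotter bounds for tubes and applications}, arXiv:2406.06884.

\bibitem{FGM} Y. Fu, L. Guth and D. Maldague, \emph{Sharp superlevel set estimates for small cap decouplings of the parabola}, arXiv:2107.13139.

\bibitem{GM1} L. Guth and D. Maldague, \emph{Amplitude dependent wave envelope estimates for the cone in $\R^3$}, arXiv:2206.01093.

\bibitem{GM2} L. Guth and D. Maldague, \emph{Small cap decoupling for the moment curve in $\R^3$}, Anal. PDE 17 (2024), 3551--3588.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020), 551--581.

\bibitem{JO} S. Jeong and C. Oh, \emph{Amplitude dependent wave envelope type estimates for moment curves and applications}, arXiv:2611.26581.

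\bibitem{J} B. Johnsrude, \emph{Small cap decoupling for the parabola with logarithmic constant}, arXiv:2305.00125.

\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.

\bibitem{KWY} J. Kim, L. Wang and C. K. Yeung, \emph{A note on small cap square function and decoupling estimates for the parabola}, arXiv:2603.07934.

\bibitem{MO} D. Maldague and C. Oh, \emph{On the small cap decoupling for the moment curve in $\R^3$}, arXiv:2411.18016.

\bibitem{O} T. Orponen, \emph{Additive properties of fractal sets on the parabola}, Ann. Fenn. Math. 48 (2023), 113--139.

\bibitem{OPP} T. Orponen, C. Puliatti and A. Py\"or\"al\"a, \emph{On Fourier transforms of fractal measures on the parabola}, preprint (2023).

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

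\bibitem{WW1} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem{WW2} H. Wang and S. Wu, \emph{Two-ends Furstenberg estimates in the plane}, preprint (2025).

\end{thebibliography}
\end{document}
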